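# Quantum Gaussian channels have Gaussian maximizers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Schatten $p\to q$ norms of every bosonic Gaussian channel with finitely many modes are determined by Gaussian inputs. No gauge symmetry is assumed. These norms are multiplicative under tensoring with an arbitrary completely positive map. For nondegenerate Gaussian kernels the maximizer is unique. As an application we find the exact hypercontractivity threshold of the bosonic Ornstein–Uhlenbeck semigroup on any number of modes.

## 1. Introduction

Lieb proved that Gaussian integral kernels have Gaussian maximizers [2]. The quantum analogue concerns
$$\|\Phi\|_{p\to q}=\sup_{X\ne0}\frac{\|\Phi(X)\|_q}{\|X\|_p},\qquad 
\Gamma_{p\to q}(\Phi)=\sup_{\tau\text{ Gaussian state}}\frac{\|\Phi(\tau)\|_q}{\|\tau\|_p},$$
where $X$ is trace class. The *Gaussian maximizer conjecture* asserts that these agree for every Gaussian channel $\Phi$, and that the norms are multiplicative. See [3], [4, Conjecture V.4 and the discussion after it], [5] and [6].

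### Previous results

The conjecture was known in the following cases.

- **$p=1$.** This is due to Giovannetti, Holevo and Mari [7] under gauge symmetry, and to Gao and Adesso [8] for all Gaussian channels.
- **$p=q$.** Frank and Lieb [5] treated gauge-covariant channels, and Holevo [6] extended the result beyond gauge covariance.
- **General $p,q$.** De Palma, Trevisan and Giovannetti [3] treated the one-mode quantum-limited attenuator and amplifier.

In the entropic limit $p,q\to1$ there are the OpenAI manuscript on the entropy photon-number inequality [10] and the relative-entropy inequality of Gao and Adesso [9].

For the Ornstein–Uhlenbeck semigroup, Beigi and Rahimi-Keshari [12] found the one-mode logarithmic Sobolev constants. Beigi and Mehrabi [11] tensorized the 2-logarithmic Sobolev constant. They also state the problem of finding the least hypercontractive time for any number of modes.

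The recent preprints [13, 14] concern a quantum Young inequality and Gaussian Markov semigroups. I have seen only excerpts of them, and they may overlap with special cases below.

### Results

**Theorem 1.** Let $\Phi$ be a Gaussian channel with finitely many input and output modes. Let $1\le p<\infty$ and $1\le q\le\infty$. For every nonzero completely positive map $\Psi$ between the trace classes of separable Hilbert spaces,
$$\|\Phi\otimes\Psi\|_{p\to q}=\Gamma_{p\to q}(\Phi)\,\|\Psi\|_{p\to q}\in(0,\infty].$$
In particular, $\|\Phi\|_{p\to q}=\Gamma_{p\to q}(\Phi)$.

What is new is the whole range $1<p<q$ for general Gaussian channels, and the arbitrary second factor $\Psi$.

From now on a *Gaussian operator* is a positive multiple of a centered Gaussian state, and *faithful* means injective. For a positive trace-class operator $\Lambda$ on a bipartite space, put
$$M(\Lambda)=\sup\{\operatorname{Tr}\Lambda(X\otimes Y):X,Y\ge0,\ \|X\|_p=\|Y\|_r=1\}.$$
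Call such a pair $(X,Y)$ *critical* if, for some $\lambda>0$,
$$\operatorname{Tr}_2\Lambda(1\otimes Y)=\lambda X^{p-1},\qquad \operatorname{Tr}_1\Lambda(X\otimes 1)=\lambda Y^{r-1}.\tag{1}$$

**Theorem 2.** Let $1<p,r<\infty$ with $1/p+1/r>1$. Let $\Omega$ be a faithful Gaussian operator on a bipartite system $AB$. Then $\Omega$ has exactly one Gaussian critical pair $(\tau,\sigma)$, and this pair is the only maximizer for $M(\Omega)$.

If $\Theta$ is a positive definite matrix on a finite-dimensional system $A'B'$, every maximizer for $\Omega\otimes\Theta$ has the form $(\tau\otimes X',\sigma\otimes Y')$. Hence $M(\Omega\otimes\Theta)=M(\Omega)M(\Theta)$.

The following even functions appear throughout:
$$h_\theta(u)=\frac{\sinh((1-\theta)u)}{\sinh(\theta u)}\quad(0<\theta<1),\qquad h_{1-\theta}=1/h_\theta .$$

Let $N$ be the total number operator and $\rho\propto e^{-\omega N}$ a thermal state, with $0<\omega<\infty$. Put $\|B\|_{p,\rho}=\|\rho^{1/2p}B\rho^{1/2p}\|_p$. The Ornstein–Uhlenbeck semigroup consists of the thermal attenuators $\Phi_g$, of transmissivity $g\in(0,1]$, that fix $\rho$.

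**Corollary 3.** Let $1<p<q<\infty$. On any number of modes, $\|\Phi_g^*(B)\|_{q,\rho}\le\|B\|_{p,\rho}$ holds for all bounded $B$ if and only if
$$g\le h_{1/p}(\omega/2)\big/h_{1/q}(\omega/2).$$

As $\omega\to0$ this becomes Nelson's condition $g\le(p-1)/(q-1)$.

### Method

Oeckl [1] shows that a Gaussian vacuum is the same datum as a complex structure on phase space. He uses coherent states to pass to the holomorphic representation of that structure. The last step of our proof of Theorem 2 (§3.4) is written in such a representation.

A general channel comes with no preferred complex structure, but a Gaussian critical point $\tau$ supplies one. In its holomorphic representation, we show that the kernel of any maximizer solves the first-order equations that characterize $\tau$.

The equations come from Lieb's doubling trick [2] and a new tensorization theorem for Hessians of Schatten norms, Theorem 4. The strategy of combining a second variation with interpolation of diagonal weights comes from the entropy proofs [9, 10]. To my recollection, so does the use of a Stieltjes representation. No result of those papers is assumed.

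We use these standard facts about Gaussian operators; see [15].

- **(G1)** They are preserved by positive powers, transposition, centered Gaussian channels, and $X\mapsto e^{-\epsilon N}Xe^{-\epsilon N}$. They are also preserved by $X\mapsto\operatorname{Tr}_A\Omega(X\otimes1)$ for Gaussian $\Omega$.
- **(G2)** A faithful one equals $C\exp(-\sum_j\omega_ja_j^\dagger a_j)$, with $0<\omega_j<\infty$, in suitable symplectic coordinates. Adding nondegenerate classical noise makes any Gaussian operator faithful.
- **(G3)** If $\Omega,Z$ are Gaussian and $Z_d$ is $Z$ displaced by $d$, then $\operatorname{Tr}\Omega Z_d=e^{-Q(d)}\operatorname{Tr}\Omega Z$ for a positive definite quadratic form $Q$.
- **(G4)** The centered Gaussian states with $\operatorname{Tr}\tau N\le C$ form a trace-norm compact set.

## 2. A tensorization theorem

Let $T:\mathbb C^I\to\mathbb C^{I'}$ be a finite matrix, and let $w,w'$ be positive functions on $I,I'$. Write $T:w\to w'$ if
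$$\sum w'|T\xi|^2\le\sum w|\xi|^2\quad\text{for all }\xi.$$
Given real functions $u$ on $I$ and $u'$ on $I'$, call $T$ *admissible* if
$$T:e^{u}\to e^{u'},\qquad T:e^{-u}\to e^{-u'},\qquad T:h_\theta(u)\to h_{\theta'}(u').$$

**Theorem 4.** Let $0<\theta'<\theta<1$. If $T_1$ is admissible for $(u,u')$ and $T_2$ is admissible for $(v,v')$, then
$$T_1\otimes T_2:\ h_\theta(u+v)\to h_{\theta'}(u'+v').$$

We use three standard rules of quadratic interpolation.

- **(W1)** The relation is preserved by positive linear combinations and integrals of weights.
- **(W2)** $T:w\to w'$ if and only if $T^*:1/w'\to1/w$.
- **(W3)** Suppose $T:w_i\to w_i'$, and let $\ell_i$ be fixed real linear forms on $\mathbb R^2$. Then $T:W\to W'$, where $W=\min_{x+y=1}\sum_iw_i\ell_i(x,y)^2$ and $W'$ is defined likewise.

To prove (W3), split $\xi=\xi_1+\xi_2$ optimally at each index, and use the splitting $T\xi=T\xi_1+T\xi_2$.

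### 2.1 An auxiliary function

Let $0<\theta\le\frac12$, $\beta=1-\theta$ and $\alpha=1-2\theta$. Put $Z(u)=h_\theta(u)\cosh u$. We consider $u^2\in(-\pi^2/4,\infty)$, so that either $u\ge0$, or $u=iy$ with $0<y<\pi/2$.

Set $I(u)=\int_0^u\sinh\beta t\,\sinh\theta t\,dt$ and $J(u)=u\sinh^2\beta u/\cosh\beta u$. Since $h_\theta'=\alpha I/\sinh^2\theta u$,
$$R(u):=\frac{Z'(u)}{u\,h_\theta(u)^2}
=\frac{\sinh u}{\sinh\beta u}\cdot\frac{\sinh\theta u}{u}+\alpha\,\frac{\cosh u}{\cosh\beta u}\cdot\frac{I(u)}{J(u)}>0.\tag{2}$$
Thus $u^2\mapsto Z(u)$ is an increasing diffeomorphism onto $(0,\infty)$. For $\zeta=Z(u)$ define
$$\eta_\theta(\zeta)=\frac{h_\theta(u)}{\cosh u}=\frac{\tanh u}{\tanh\theta u}-1,\qquad K_\theta(\zeta)=2+\frac1\zeta+\eta_\theta(\zeta).$$

**Lemma 5.**

(a) There are a constant $c_0\ge0$ and a nonzero positive measure $\nu_\theta$ on $[0,\infty)$ with $\eta_\theta(\zeta)=c_0+\int(\zeta+t)^{-1}d\nu_\theta(t)$.

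(b) If $\theta'<\theta\le\frac12$, then $K_\theta/K_{\theta'}$ is nondecreasing.

*Proof.* (a) The function $G=h_\theta'/h_\theta=\beta\coth\beta u-\theta\coth\theta u$ is holomorphic and bounded on $\{\operatorname{Re}u\ge0,\ |\operatorname{Im}u|\le\pi\}$. It is purely imaginary on the imaginary axis. With $\gamma=\cos2\pi\theta=\cos2\pi\beta$,
$$\operatorname{Re}G(x\pm i\pi)=\frac{\beta\sinh2\beta x}{\cosh2\beta x-\gamma}-\frac{\theta\sinh2\theta x}{\cosh2\theta x-\gamma}\ge0,$$
because
$$\frac{t\sinh t}{\cosh t-\gamma}=t\coth\frac t2\cdot\frac{\cosh t-1}{\cosh t-\gamma}$$
increases with $t>0$. By the maximum principle, $\operatorname{Re}G\ge0$ on this half-strip.

On $S=\{\operatorname{Re}u>0,\ 0<\operatorname{Im}u<\pi\}$ let $F=\log\cosh u+\log h_\theta(u)$, with the branches that are real on the real axis. Then $\operatorname{Re}F'=\operatorname{Re}\tanh u+\operatorname{Re}G>0$. Since $S$ is convex, $F$ is injective. Also $\partial_y\operatorname{Im}\log h_\theta=\operatorname{Re}G\ge0$, so $\operatorname{Im}F(x+i\pi)\ge\pi$ for $x>0$.

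We claim that $F(S)$ contains $\Sigma=\{0<\operatorname{Im}w<\pi\}$. The set $F(S)\cap\Sigma$ is open and nonempty. Suppose $F(u_k)\to w\in\Sigma$. The $u_k$ are bounded, since $|Z|\to\infty$ as $\operatorname{Re}u\to\infty$. A limit point cannot lie on either axis, where $Z$ is real. Nor can it lie on the top edge, where $\operatorname{Im}F\ge\pi$. So $F(S)\cap\Sigma$ is also closed in $\Sigma$, which proves the claim.

Hence $u(\zeta)=F^{-1}(\log\zeta)$ is holomorphic on the upper half-plane. By injectivity of $F$, near $(0,\infty)$ its square agrees with the local inverse of $u^2\mapsto Z$. By reflection, $\eta_\theta$ therefore extends holomorphically to $\mathbb C\setminus(-\infty,0]$.

For $u=x+iy\in S$ we have $\sin2\theta y\ge\max(0,\theta\sin2y)$ and $\sinh2\theta x\le\theta\sinh2x$. Therefore
$$\arg\tanh u=\arctan\frac{\sin2y}{\sinh2x}\le\arctan\frac{\sin2\theta y}{\sinh2\theta x}=\arg\tanh\theta u .$$
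So $\operatorname{Im}\eta_\theta\le0$ on the upper half-plane. A nonnegative function on $(0,\infty)$ with such an extension has the stated Stieltjes representation [16, Chapter 7]. The measure is nonzero because $\eta_\theta(0+)=\infty$.

(b) At $\zeta=Z(u)$ we have
$$K_\theta=\frac{\sinh^2u}{\cosh u\,\sinh\theta u\,\sinh\beta u},\qquad \partial_\theta\log h_\theta(u)=-uK_\theta\coth u .$$
At fixed $\zeta$ this gives $\partial_\theta u=uK_\theta\coth u\cdot Z/Z'$. Since $\eta_\theta=\zeta/\cosh^2u$, we obtain
$$\partial_\theta\log K_\theta(\zeta)=-2/R(u),$$
where the case $u=0$ follows by continuity. Integrating in $\theta$, it suffices to show that $R$ increases with $u^2$.

The three explicit quotients in (2) are positive and increase with $u^2$. The quotient
$$\frac{J'}{I'}=\Big(\frac{\tanh\beta u}{u}+\beta(2-\tanh^2\beta u)\Big)\frac{u}{\sinh\theta u}$$
is positive and decreases with $u^2$. Apply the monotone form of l'Hôpital's rule on the real and imaginary segments separately. It shows that $I/J$ increases with $u^2$. ∎

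We write
$$s_\theta(\zeta,\zeta')=-\frac{\eta_\theta(\zeta)-\eta_\theta(\zeta')}{\zeta-\zeta'}=\int\frac{d\nu_\theta(t)}{(\zeta+t)(\zeta'+t)}>0.\tag{3}$$
The integral also defines $s_\theta$ on the diagonal.

### 2.2 An intermediate weight

Let $P=(u,h)$ and $Q=(v,k)$ be points of $\mathbb R\times(0,\infty)$. Put
$$c=\cosh u,\quad d=\cosh v,\quad U=\sinh u,\quad V=\sinh v,$$
$$m_1=1+h^2+2hc,\quad m_2=1+k^2+2kd,\quad \tanh\varphi=\frac U{h+c},\quad\tanh\psi=\frac V{k+d}.$$
Then
$$(\cosh\psi,\sinh\psi)=\frac{(k+d,\ V)}{\sqrt{m_2}},\qquad(\cosh(v-\psi),\sinh(v-\psi))=\frac{(kd+1,\ kV)}{\sqrt{m_2}},\tag{4}$$
and likewise for $\varphi$. For $s>0$ define
$$W(P,Q;s)=\min_{x+y=1}\Big[ke^ux^2+ke^{-u}y^2+\frac h{2d}(e^{\psi-v}x+e^{v-\psi}y)^2+\frac{k}{2d^2cs}(e^\psi x-e^{-\psi}y)^2\Big].\tag{5}$$
This is nonincreasing in $s$.

The minimum of a positive definite binary form on $x+y=1$ is its determinant divided by its value at $(1,-1)$. Computing the determinant by Cauchy–Binet shows that $W$ is the ratio of the first to the second component of $s\mathbf a+\mathbf b/(cd)$, where
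$$\mathbf a=\big(kd+h\cosh(u+2v-2\psi),\ \ 2cd+2hk\sinh^2\psi\big),$$
$$\mathbf b=\big(hd+k\cosh(u-2\psi),\ \ 2\cosh^2\psi\big).$$

Let $\mathbf a^*$ be $\mathbf a$ with $P$ and $Q$ exchanged. We need the identity
$$(hc-kd)\,\mathbf b+(kc-hd)\,\mathbf a=\frac{d\,m_1}{h}\,(\mathbf a^*-\mathbf a).\tag{6}$$
To check it, use (4) to write
$$\mathbf a=\Big(hc+kd+\tfrac{2hk}{m_2}[kcV^2+(kd+1)UV],\ \ 2cd+\tfrac{2hk}{m_2}V^2\Big),$$
$$\mathbf b=\Big(kc+hd+\tfrac{2k}{m_2}[cV^2-(k+d)UV],\ \ 2+\tfrac{2}{m_2}V^2\Big).$$
Now use
$$(hc-kd)+hk(kc-hd)=hc\,m_2-kd\,m_1,$$
$$h(kc-hd)(kd+1)-(hc-kd)(k+d)=d\,[(hc+1)m_2-(kd+1)m_1].$$
Both sides of (6) then reduce to
$$2kd\,\Big(hdU^2+(hc+1)UV-\tfrac{m_1}{m_2}[kcV^2+(kd+1)UV],\ \ U^2-\tfrac{m_1}{m_2}V^2\Big).$$

Let $\mathcal C_\theta$ be the graph of $h_\theta$ over $\mathbb R$. For $\theta\le\frac12$, $Q\in\mathcal C_\theta$ and arbitrary $P$, define
$$W_\theta(P,Q)=W\big(P,Q;\,s_\theta(hc,kd)\big).$$

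**Lemma 6.** Let $\theta\le\frac12$ and $Q\in\mathcal C_\theta$.

(a) If $T:e^{\pm u}\to e^{\pm u'}$ and $T:h\to h'$ for some positive weights $h,h'$, then $T:W_\theta((u,h),Q)\to W_\theta((u',h'),Q)$.

(b) If $P\in\mathcal C_\theta$, then $W_\theta(P,Q)=h_\theta(u+v)$.

(c) If $P\in\mathcal C_{\theta'}$ with $\theta'<\theta$, then $W_{\theta'}(Q,P)\le W_\theta(P,Q)$.

*Proof.* (a) By (W1) and (W2), the relation is preserved by harmonic means of weights. It therefore holds for $1/c$, and then for $h+t/c$ with $t\ge0$. By (3),
$$c\,s_\theta(hc,kd)=\int\frac1{h+t/c}\,\frac{d\nu_\theta(t)}{kd+t}.$$
So by (W1) and (W2) again, it holds for $1/(cs_\theta)$. The linear forms in (5) depend only on $Q$, so (W3) applies.

For (b) and (c), put $\zeta_1=hc$, $\zeta_2=kd$ and $s=s_\theta(\zeta_1,\zeta_2)$. By continuity we may assume $\zeta_1\ne\zeta_2$. We have
$$(\zeta_1-\zeta_2)s=k/d-\eta_\theta(\zeta_1),\qquad m_1/\zeta_1=2+1/\zeta_1+h/c.$$
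Dividing (6) by $cd$ shows that $\mathbf v=s\mathbf a+\mathbf b/(cd)$ satisfies
$$(\zeta_1-\zeta_2)\,\mathbf v=\frac{m_1}{\zeta_1}\,\mathbf a^*-K_\theta(\zeta_1)\,\mathbf a.\tag{7}$$

(b) Here $m_1/\zeta_1=K_\theta(\zeta_1)$, so $\mathbf v$ is proportional to $\mathbf a^*-\mathbf a$. Using $\sinh(u-\varphi)=h\sinh\varphi$ and $\sinh(v-\psi)=k\sinh\psi$, we find
$$\mathbf a^*-\mathbf a=2hk\sinh(\varphi-\psi)\,\big(\sinh(u+v-\varphi-\psi),\ \sinh(\varphi+\psi)\big).$$
On $\mathcal C_\theta$ we have $\varphi=\theta u$ and $\psi=\theta v$, so the ratio of the components is $h_\theta(u+v)$.

(c) Here $m_1/\zeta_1=K_{\theta'}(\zeta_1)$. Let $\chi=K_\theta/K_{\theta'}$, and let $\mathbf v'$ be the corresponding vector for $W_{\theta'}(Q,P)$. Equation (7) and its exchanged version read
$$\frac{\mathbf v}{K_{\theta'}(\zeta_1)}=\frac{\mathbf a^*-\chi(\zeta_1)\mathbf a}{\zeta_1-\zeta_2},\qquad
\frac{\mathbf v'}{K_{\theta'}(\zeta_2)}=\frac{\mathbf a^*-\chi(\zeta_2)\mathbf a}{\zeta_1-\zeta_2}.$$
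By Lemma 5(b), $\mathbf v'$ is a positive multiple of $\mathbf v+t\mathbf a$ for some $t\ge0$. Hence
$$W_{\theta'}(Q,P)=W(P,Q;s+t)\le W(P,Q;s).\qquad∎$$

### 2.3 Proof of Theorem 4

*Case $\theta\le\frac12$.* Put $P'=(u',h_{\theta'}(u'))$ and $Q=(v,h_\theta(v))$. Apply Lemma 6(a,b), first at each fixed index of the second factor, then at each fixed index of the first. This gives
$$T_1\otimes1:\ h_\theta(u+v)\to W_\theta(P',Q),\qquad 1\otimes T_2:\ W_{\theta'}(Q,P')\to h_{\theta'}(u'+v').$$
By Lemma 6(c), these two estimates can be composed.

*Case $\theta'\ge\frac12$.* By (W2), the adjoints are admissible for the parameters $(1-\theta',1-\theta)$. Apply the first case, then (W2) again.

*Case $\theta'<\frac12<\theta$.* For $\vartheta\le\frac12$ we have $h_\vartheta(v)\ge e^{(1-2\vartheta)|v|}$. Also $|(\log h_\vartheta)'|\le1-2\vartheta$, because $x\coth x$ is 1-Lipschitz. Hence $h_\vartheta(u+v)\le h_\vartheta(u)h_\vartheta(v)$. Taking reciprocals gives the reverse inequality for $\vartheta\ge\frac12$. The claim now follows from
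$$T_1\otimes T_2:h_\theta(u)h_\theta(v)\to h_{\theta'}(u')h_{\theta'}(v').\qquad∎$$

## 3. Proof of Theorem 2

### 3.1 Existence and regularity

Let $\Lambda=\Omega\otimes\Theta$. A maximizing sequence $(X_k,Y_k)$ has a subsequence converging in the weak operator topology. The products $X_k\otimes Y_k$ are bounded and converge weakly, and $\Lambda$ is trace class. So a maximizer exists.

Let $(X,Y)$ be any maximizer. Equality in Hölder's inequality gives (1). Since $\Lambda$ is faithful, so are $X$ and $Y$. Since $X,Y\le1$,
$$X^p\le X^{p-1}\le\lambda^{-1}\operatorname{Tr}_2\Lambda.\tag{8}$$
Powers of the Gaussian marginal $\Omega_A$ have finite energy. Operator monotonicity of powers in $(0,1]$ then gives $\operatorname{Tr}X^sN<\infty$ for all $s>0$. Thus:

> For every quadrature $L$ and every $s>0$, the operator $LX^s$ is Hilbert–Schmidt. The same holds for $Y$.

Next, maximize $\operatorname{Tr}\Omega(X\otimes Y)$ over Gaussian pairs only. By (G1), the unrestricted best response to a Gaussian operator is Gaussian. In a maximizing sequence, replace $Y_k$ and then $X_k$ by best responses. As in (8), the states $X_k^p$ and $Y_k^r$ then have bounded energy. By (G4) the Gaussian supremum is attained. Each member of an optimal Gaussian pair is a best response to the other, so the pair is critical.

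Fix **any** Gaussian critical pair $(\tau,\sigma)$ for $\Omega$. Both operators are faithful, so we may write
$$\tau=C\exp\Big(-\sum_j\omega_ja_j^\dagger a_j\Big).$$
The $a_j$ define the complex structure that we shall use.

### 3.2 Three estimates

In an eigenbasis of $X$, with eigenvalues $x_i$, put
$$u_{ij}=\frac p2\log\frac{x_i}{x_j},\qquad|\delta|_w^2=\sum_{i,j}(x_ix_j)^{p/2-1}\,w(u_{ij})\,|\delta_{ij}|^2 .$$
For $\delta=X^{1/2}fX^{1/2}$ this gives $|\delta|^2_{e^u}=\operatorname{Tr}X^pff^*$ and $|\delta|^2_{e^{-u}}=\operatorname{Tr}X^pf^*f$. Also
$$|\delta|^2_{h_{1/p}}=\sum_{i,j}\frac{x_i^{p-1}-x_j^{p-1}}{x_i-x_j}\,|\delta_{ij}|^2,\tag{9}$$
where the quotient means the derivative if $x_i=x_j$.

We use the same notation at $\tau$ and at $\tau\otimes X$, where the variables $u$ of the two factors add. At $Y$, $\sigma$ and $\sigma\otimes Y$ we replace $p$ by $r$. The *three weight pairs* are
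$$(w,\tilde w)=(e^u,e^{-u}),\quad(e^{-u},e^u),\quad(h_{1/p},h_{1/r}).$$

Define
$$b(\delta,\varepsilon)=\lambda^{-1}\operatorname{Tr}\Lambda(\delta\otimes\varepsilon),\qquad m(\delta)=\operatorname{Tr}X^{p-1}\delta,\qquad m'(\varepsilon)=\operatorname{Tr}Y^{r-1}\varepsilon,$$
and $b^\circ(\delta,\varepsilon)=b(\delta,\varepsilon)-m(\delta)m'(\varepsilon)$. By (1), $b^\circ(X,\cdot)=0$ and $b^\circ(\cdot,Y)=0$.

**Lemma 7.** For each of the three weight pairs, $|b^\circ(\delta,\varepsilon)|\le|\delta|_w|\varepsilon|_{\tilde w}$ whenever $\delta,\varepsilon$ have finitely many nonzero entries in the eigenbases.

*Proof.* By (1), the state $\varrho=\lambda^{-1}(X\otimes Y)^{1/2}\Lambda(X\otimes Y)^{1/2}$ has marginals $X^p$ and $Y^r$. Write $\delta=X^{1/2}fX^{1/2}$ and $\varepsilon=Y^{1/2}gY^{1/2}$. Then $b^\circ(\delta,\varepsilon)$ is the covariance of the commuting operators $f\otimes 1$ and $1\otimes g$ in $\varrho$. Cauchy–Schwarz, applied in the two orders, gives the first two estimates.

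For Hermitian $\delta$ and small real $t$, we have $X+t\delta\ge0$ and, by (9),
$$\operatorname{Tr}(X+t\delta)^p=1+pt\,m(\delta)+\tfrac p2t^2|\delta|^2_{h_{1/p}}+O(t^3).$$
Take $\varepsilon$ Hermitian too, and expand the logarithm of
$$b(X+t\delta,Y+t\varepsilon)\le\|X+t\delta\|_p\|Y+t\varepsilon\|_r$$
to second order. This gives
$$2b^\circ(\delta,\varepsilon)\le|\delta|^2_{h_{1/p}}+|\varepsilon|^2_{h_{1/r}}-(p-1)m(\delta)^2-(r-1)m'(\varepsilon)^2 .$$
Drop the last two terms. Since the weights are even, the squared norms split over Hermitian and anti-Hermitian parts. So $2\operatorname{Re}b^\circ(\delta,\varepsilon)\le|\delta|^2+|\varepsilon|^2$ for general $\delta,\varepsilon$. Optimizing over phase and scale gives the third estimate. ∎

Let $b_0$ be the form $b$ for $(\Omega,\tau,\sigma)$. Let $\mathcal O_\tau$ be the span of the operators $\tau^{1/2}a_j\tau^{1/2}$ and $\tau^{1/2}a_j^\dagger\tau^{1/2}$. In the number basis of the $a_j$, these matrices have disjoint supports. On each support $u$ is constant, equal to $\pm p\omega_j/2$. Thus $\mathcal O_\tau$ is a finite-dimensional weighted space as in Section 2.

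The space $\mathcal O_\tau$ contains $L\tau$ and $\tau L$ for every quadrature $L$. Its Hermitian elements are exactly the operators $i[L,\tau]$ with $L$ a real linear combination of quadratures. Define $\mathcal O_\sigma$ in the same way.

**Lemma 8.** There is $\kappa\in(0,1)$ such that $|b_0(\delta,\varepsilon)|\le\kappa|\delta|_w|\varepsilon|_{\tilde w}$ on $\mathcal O_\tau\times\mathcal O_\sigma$, for each of the three weight pairs.

*Proof.* By finite dimensionality, it suffices to prove strict inequality with constant 1 for nonzero $\delta,\varepsilon$.

For the first two pairs use Cauchy–Schwarz as above. Now $f,g$ are linear in the quadratures, and the corresponding state $\varrho_0$ is faithful. Equality would make a nonzero linear combination of quadratures vanish on the dense range of $\varrho_0^{1/2}$. This is impossible for a nonzero closable operator.

For the third pair let $\tau_t=e^{itL}\tau e^{-itL}$ and $\sigma_t=e^{itL'}\sigma e^{-itL'}$, with $L,L'$ real linear combinations of quadratures, not both zero. Put $\delta=i[L,\tau]$ and $\varepsilon=i[L',\sigma]$. By (G3), $b_0(\tau_t,\sigma_t)=e^{-Ct^2}$ with $C>0$. By (1) and (9),
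$$b_0(\ddot\tau_0,\sigma)=-\operatorname{Tr}\tau^{p-1}[L,[L,\tau]]=-|\delta|^2_{h_{1/p}},$$
and similarly for $\sigma$. The second derivative at $t=0$ therefore gives
$$2b_0(\delta,\varepsilon)<|\delta|_{h_{1/p}}^2+|\varepsilon|_{h_{1/r}}^2.$$
Pass to non-Hermitian arguments as in Lemma 7. ∎

**Lemma 9.** Let $\mathcal S_2$ denote the Hilbert–Schmidt operators. If $D\in\mathcal O_\tau\otimes\mathcal S_2$ and $E\in\mathcal O_\sigma\otimes\mathcal S_2$ have finite norms on the right below, then
$$|(b_0\otimes b)(D,E)|\le\kappa\,|D|_{h_{1/p}}\,|E|_{h_{1/r}}.\tag{10}$$

*Proof.* Absorb the factors $(x_ix_j)^{p/4-1/2}$, and their analogues, into the coordinates. A bilinear bound with weights $(w,\tilde w)$ then says that the matrix of the form satisfies $T:w\to1/\tilde w$.

By Lemmas 7 and 8, the matrices of $b_0/\kappa$ and of all finite sections of $b^\circ$ are admissible, with $\theta=1/p$ and $\theta'=1-1/r<\theta$. Theorem 4 gives (10) for $b_0\otimes b^\circ$ on finite sections. Truncations of $D,E$ in the second factor converge in operator norm and do not increase the weighted norms. So (10) holds for $b_0\otimes b^\circ$ in general.

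Put $\delta=(\mathrm{id}\otimes m)D$ and $D^\circ=D-\delta\otimes X$. Define $\varepsilon$ and $E^\circ$ likewise. Since $X$ is diagonal and $(\mathrm{id}\otimes m)D^\circ=0$, this decomposition is orthogonal:
$$|D|^2=|D^\circ|^2+|\delta|^2,\qquad |E|^2=|E^\circ|^2+|\varepsilon|^2.$$
Moreover,
$$(b_0\otimes b)(D,E)=(b_0\otimes b^\circ)(D^\circ,E^\circ)+b_0(\delta,\varepsilon).$$
Lemma 8 and Cauchy–Schwarz finish the proof. ∎

### 3.3 Doubling

On two copies of $A$, with position and momentum operators $Q_j,P_j$, let
$$\mathcal G=\sum_j(Q_j\otimes P_j-P_j\otimes Q_j).$$
The unitary $e^{it\mathcal G}$ rotates the two copies into each other. The expression for $\mathcal G$ is the same in all symplectic coordinates, so
$$i\mathcal G=\sum_j(a_j^\dagger\otimes a_j-a_j\otimes a_j^\dagger).$$
Define $\mathcal G'$ likewise on two copies of $B$. The simultaneous rotation preserves the covariance matrix of $\Omega\otimes\Omega$. It therefore preserves $\Omega\otimes\Omega$, and hence the form $\mathcal B=b_0\otimes b$.

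Put $\hat X=\tau\otimes X$ and $\hat Y=\sigma\otimes Y$, and let $\hat X_t,\hat Y_t$ be their rotations. Each rotated pair is critical. That is, for bounded $F$,
$$\mathcal B(F,\hat Y_t)=\operatorname{Tr}\hat X_t^{p-1}F,\qquad\mathcal B(\hat X_t,F)=\operatorname{Tr}\hat Y_t^{r-1}F.\tag{11}$$
By §3.1, $\mathcal G\hat X^s$ is Hilbert–Schmidt for every $s>0$. So $t\mapsto\hat X_t^s$ is differentiable in $\mathcal S_2$, with derivative $i[\mathcal G,\hat X^s]$ at $t=0$. The same holds for $\hat Y$. Let
$$D=i[\mathcal G,\hat X]\in\mathcal O_\tau\otimes\mathcal S_2,\qquad E=i[\mathcal G',\hat Y]\in\mathcal O_\sigma\otimes\mathcal S_2 .$$

Differentiate the first equation of (11) at $t=0$, with $F=D$. If $z_\mu$ are the eigenvalues of $\hat X$, we obtain
$$\mathcal B(D,E)=\sum_{\mu,\nu}|\mathcal G_{\mu\nu}|^2(z_\mu-z_\nu)(z_\mu^{p-1}-z_\nu^{p-1})=|D|^2_{h_{1/p}}<\infty.$$
The second equation gives $\mathcal B(D,E)=|E|^2_{h_{1/r}}$ in the same way. Lemma 9 now yields $|D|^2\le\kappa|D|^2$. Hence $D=0$.

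### 3.4 Identification in the holomorphic representation

Using $a_j\tau=e^{-\omega_j}\tau a_j$, we find
$$0=D=\sum_j\Big[a_j^\dagger\tau\otimes(a_jX-e^{-\omega_j}Xa_j)+\tau a_j\otimes(Xa_j^\dagger-e^{-\omega_j}a_j^\dagger X)\Big].$$
The first tensor factors are linearly independent, so every second factor vanishes.

Let $e_0$ be the vacuum of the complex structure defined by the $a_j$. Let $e_w=\exp(\sum_j w_ja_j^\dagger)e_0$ be its coherent vectors. They span a dense subspace [1, §§3.2–3.3]. The kernel $k(z,w)=\langle e_{\bar z},Xe_w\rangle$ is entire, with values in the matrices on $A'$. The relations just obtained say that
$$\partial_{z_j}k=e^{-\omega_j}w_jk,\qquad\partial_{w_j}k=e^{-\omega_j}z_jk .$$
Thus
$$k(z,w)=\exp\Big(\sum_je^{-\omega_j}z_jw_j\Big)k(0,0).$$
The exponential is the kernel of $\tau/C$, so $X=\tau\otimes X'$. Since $E=0$ as well, $Y=\sigma\otimes Y'$.

Taking $A'$ and $B'$ one-dimensional shows that every maximizer for $\Omega$ equals every Gaussian critical pair. This gives both uniqueness statements, and the product formula follows. ∎

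## 4. Proof of Theorem 1

Product inputs give the inequality "$\ge$". After a displacement of the output, we may assume that $\Phi$ is centered.

**The case $q<p$.** A Gaussian state with covariance $\gamma$ has $s$-norm comparable to $(\det\gamma)^{(1/s-1)/2}$. On $n$ input modes take $\gamma=t\mathbb 1$. The output covariance has determinant $O(t^{2n})$. The norm ratio is therefore at least a constant times $t^{n(1/q-1/p)}$, and both sides of the theorem are infinite.

**Reductions for $p\le q$.** Compress the input and output of $\Psi$ by increasing finite-rank projections. This does not increase its norm, and $(\Phi\otimes\Psi)(X)$ is recovered in the trace-norm limit. So we may assume that $\Psi$ is finite-dimensional.

Let $\mathcal N_\epsilon$ add isotropic classical noise of variance $\epsilon$, and let $G=e^{-\epsilon N}$. Put
$$\Phi_\epsilon(X)=\mathcal N_\epsilon\Phi\big(G\,\mathcal N_\epsilon(X)\,G\big).$$
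The added maps preserve Gaussianity and contract every Schatten norm. Hence $\Gamma_{p\to q}(\Phi_\epsilon)\le\Gamma_{p\to q}(\Phi)$. Also $(\Phi_\epsilon\otimes\Psi)(X)\to(\Phi\otimes\Psi)(X)$ in trace norm as $\epsilon\to0$. It therefore suffices to prove
$$\|(\Phi_\epsilon\otimes\Psi)(X)\|_q\le\Gamma_{p\to q}(\Phi_\epsilon)\,\|\Psi\|_{p\to q}\,\|X\|_p.\tag{12}$$

Let $\xi=\sum_{\mathbf n}|\mathbf n\rangle\otimes G|\mathbf n\rangle$, summed over the number basis. This is an unnormalized two-mode squeezed vacuum. Then
$$\Omega=(\mathcal N_\epsilon\otimes\mathcal N_\epsilon\Phi)(|\xi\rangle\langle\xi|)$$
is a faithful Gaussian operator, and $\Phi_\epsilon(X)=\operatorname{Tr}_A\Omega(X^{\mathsf T}\otimes1)$.

Let $\Theta$ be the Choi matrix of $\Psi$. By continuity we may assume $\Theta>0$. For every positive trace-class $\Lambda$, Cauchy–Schwarz gives
$$|\operatorname{Tr}\Lambda(X\otimes Y)|^2\le\operatorname{Tr}\Lambda(|X|\otimes|Y|)\cdot\operatorname{Tr}\Lambda(|X^*|\otimes|Y^*|).\tag{13}$$

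**The case $1<p<q<\infty$.** Let $1/r=1-1/q$. Duality and (13) give $\|\Phi_\epsilon\otimes\Psi\|_{p\to q}=M(\Omega\otimes\Theta)$ and $\|\Psi\|_{p\to q}=M(\Theta)$. Theorem 2 now gives (12).

**The endpoints.** Choose $1<p_k<q_k<\infty$ with $(p_k,q_k)\to(p,q)$. Let $\tau_k$ be the corresponding Gaussian maximizers, with values $\lambda_k$. Testing on the vacuum gives $\lambda_k\ge\langle0|\Omega|0\rangle>0$.

By (8) and (G4), a subsequence of $\tau_k^{p_k}$ converges to a Gaussian state, which we write as $\tau^p$. Since $p<\infty$, we have $\tau_k\to\tau$ in operator norm. The map $\Phi_\epsilon$ is bounded from operator norm to trace norm. Hence
$$\lambda_k=\|\Phi_\epsilon(\tau_k^{\mathsf T})\|_{q_k}\to\|\Phi_\epsilon(\tau^{\mathsf T})\|_q\le\Gamma_{p\to q}(\Phi_\epsilon).$$
Passing to the limit in $\|(\Phi_\epsilon\otimes\Psi)(X)\|_{q_k}\le\lambda_k\|\Psi\|_{p_k\to q_k}\|X\|_{p_k}$ gives (12). ∎

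## 5. Proof of Corollary 3

Put $1/r=1-1/q$, $u=\omega/2$, $z=e^{-\omega}$ and $\bar n=z/(1-z)$. Put $h=h_{1/p}(u)$ and $h'=h_{1/r}(u)$. The claimed condition is $g\le hh'$, and $hh'<1$.

Apply $\mathrm{id}\otimes\Phi_g$ to the canonical purification of $\rho$, and call the result $\varpi$. Both marginals of $\varpi$ equal $\rho$, and
$$\operatorname{Tr}\varpi(a_j\otimes a_j)=\sqrt{g\,\bar n(\bar n+1)}.$$
By duality, hypercontractivity is equivalent to
$$|\operatorname{Tr}\varpi(A\otimes B)|\le\|A\|_{r,\rho}\|B\|_{p,\rho}\quad\text{for all bounded }A,B.\tag{14}$$

**Necessity.** Equality holds in (14) at $A=B=1$. The second-variation argument of Lemma 7 therefore applies to finite-matrix perturbations of this pair. Apply it to truncations of $a_1$ on both sides and pass to the limit. This gives $g\,\bar n(\bar n+1)\le hh'\,\bar n(\bar n+1)$.

**Sufficiency.** By continuity, assume $g<hh'$. Inverting the covariance of the Husimi function of $\varpi$ gives
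$$\langle e_v\otimes e_w,\varpi\,e_v\otimes e_w\rangle=C\exp\big(x|v|^2+x|w|^2+2y\operatorname{Re}(v\cdot w)\big),$$
where
$$x=\frac{z(1-g)}{1-gz},\qquad y=\frac{\sqrt{gz}\,(1-z)}{1-gz}.$$

Let $L=\rho^{1/2r}\otimes\rho^{1/2p}$, and consider the positive semidefinite matrix $\Omega=L^{-1}\varpi L^{-1}$ in the number basis. Up to a constant, its kernel is obtained by replacing $(v,w)$ with $(z^{-1/2r}v,z^{-1/2p}w)$. Its trace is the integral of this kernel against $e^{-|v|^2-|w|^2}$, suitably normalized. Since $x\le z$, the integral is finite when
$$(z^{1/r}-x)(z^{1/p}-x)>y^2.$$
From $z^s=(h_s(u)+e^{-u})/(h_s(u)+e^u)$ we get
$$z^s-x=\frac{1-z}{1-gz}\cdot\frac{h_s(u)+ge^{-u}}{h_s(u)+e^u}.$$
The finiteness condition becomes $(hh'-g)(1-gz)>0$, which holds. So $\Omega$ is a Gaussian operator.

The state $\varpi$ is faithful, since its symplectic eigenvalues are $\sqrt{(\bar n+\frac12)^2-g\bar n(\bar n+1)}>\frac12$. Suppose $\Omega$ were not faithful. Then some normal-mode annihilator $\tilde a$ would satisfy $\tilde a\,\Omega=0$. The nonzero one-photon vector $\tilde a^\dagger|0\rangle$ would lie in both $\ker\Omega$ and $\operatorname{ran}L$. This contradicts the faithfulness of $\varpi=L\Omega L$.

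Since both marginals of $\varpi$ equal $\rho$, the pair $(\rho^{1/r},\rho^{1/p})$ is a Gaussian critical pair for $\Omega$, with exponents $(r,p)$ and $\lambda=1$. Theorem 2 gives $M(\Omega)=1$. Together with (13), this proves (14). ∎

## References

1. R. Oeckl, *The Schrödinger representation and its relation to the holomorphic representation in linear and affine field theory*, J. Math. Phys. 53 (2012).
2. E. H. Lieb, *Gaussian kernels have only Gaussian maximizers*, Invent. Math. 102 (1990), 179–208.
3. G. De Palma, D. Trevisan, V. Giovannetti, *The one-mode quantum-limited Gaussian attenuator and amplifier have Gaussian maximizers*, arXiv:1610.09967.
4. G. De Palma, D. Trevisan, V. Giovannetti, *Gaussian optimizers for entropic inequalities in quantum information*, arXiv:1803.02360.
5. R. L. Frank, E. H. Lieb, *Norms of quantum Gaussian multi-mode channels*, arXiv:1704.08720.
6. A. S. Holevo, *On quantum Gaussian optimizers conjecture in the case q=p*, arXiv:1707.02117.
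7. V. Giovannetti, A. S. Holevo, A. Mari, *Majorization and additivity for multimode bosonic Gaussian channels*, Theor. Math. Phys. 182 (2015).
8. Y. Gao, G. Adesso, *Gaussian is all you need: Rényi optimizers and optical channel simulation*, arXiv:2611.33955.
9. Y. Gao, G. Adesso, *Entanglement cost and classical capacity of multimode Gaussian states and channels*, arXiv:2611.22915.
10. OpenAI, manuscript on the entropy photon-number inequality (2026), as cited in [11].
11. S. Beigi, H. Mehrabi, *From qubit tensorization to Gaussian optimizers in bosonic systems*, arXiv:2610.28902.
12. S. Beigi, S. Rahimi-Keshari, *A meta logarithmic-Sobolev inequality for phase-covariant Gaussian quantum channels* (2023).
13. *Quantum sharp Young inequality*, arXiv:2612.16469.
14. *Entropy contraction and hypercontractivity for Gaussian quantum Markov semigroups*, arXiv:2610.06201.
15. A. Serafini, *Quantum Continuous Variables*, CRC Press, 2017.
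16. R. Schilling, R. Song, Z. Vondraček, *Bernstein Functions*, 2nd ed., De Gruyter, 2012.
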